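# Universal tautological relations for stable maps come from stable curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bae asked whether there are tautological relations on moduli spaces of stable maps that hold for all targets but do not come from moduli spaces of curves. We prove, in every genus and in Chow, that every relation given by one polynomial formula for all targets comes from stable curves. This includes all double ramification relations. The method also proves the conjecture of Bae and Schmitt that the Chow ring of the stack of prestable curves is detected on stable curves. Finally, we prove Oprea's conjecture that the cohomology of the space of genus zero stable maps to any $G/P$ is tautological.

## 1. Introduction

We work over $\mathbb C$ with rational coefficients. Targets $X$ are smooth, connected and projective.

Bae [Ba] defined a strata algebra $S_{g,n,\beta}(X)$, spanned by decorated graphs, and a map
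$$q:S_{g,n,\beta}(X)\to CH_*(\overline{\mathcal M}_{g,n}(X,\beta)).$$
Its kernel consists of the tautological relations. He asked whether some construction valid for all targets gives new relations, and whether these give new identities among Gromov–Witten invariants.

The word "new" is made precise in [Ba, §4]. Let $I$ be the smallest system of ideals that contains the pull-backs of all tautological relations on the stacks $\mathfrak M_{g,n}$ of prestable curves and is closed under forgetful and gluing push-forwards. A relation is *obtained from curves* if it lies in $I$.

**Previous results.** Bae constructed the double ramification (DR) relations for all targets. They were lifted to the Picard stack in [BHPSS]. He showed by hand that several of them lie in $I$, including the relations of Lee and Pandharipande, but the question remained open already for $g=n=1$ in codimension two [Ba, §4.2].

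In genus zero, Oprea found all relations among divisors for type A flag varieties [O2], and Mustață and Mustață found a presentation for $\mathbb P^r$ [MM]. Bae and Schmitt found all relations on $\mathfrak M_{0,n}$ [BS2]. I know of no general classification in positive genus.

**The main theorem.** Let $\mathsf A=\mathbb Q[a_1,\dots,a_r,\mathrm{ch}_1,\mathrm{ch}_2,\dots]$, where the $a_i$ have arbitrary positive degrees and $\deg \mathrm{ch}_k=k$. A *universal expression* is a finite linear combination, with coefficients in $\mathbb Q[\mathsf d]$, of prestable graphs decorated by $\psi$ classes, elements of $\mathsf A$, and symbols $\kappa_k(\alpha)$ with $k\ge -1$ and $\alpha\in\mathsf A$. Details are in §2.

Such an expression specializes to $S_{g,n,\beta}(X)$. We send $a_i$ to any class in $CH^{\deg a_i}(X)$, send $\mathrm{ch}_k$ to $\mathrm{ch}_k(T_X)$ and $\mathsf d$ to $\dim X$, and sum over the splittings of $\beta$. The expression is a *universal relation* if all its specializations lie in $\ker q$. For a divisor $a$, the symbol $\kappa_{-1}(a)$ is the degree of $a$ at a vertex, so coefficients may depend polynomially on these degrees.

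**Theorem A.** *Every specialization of a universal relation is, in $S_{g,n,\beta}(X)$, a linear combination of elements*
$$\pi_*\Big(\mathrm{st}^*\rho\cdot\prod_{i=1}^{n+N}\mathrm{ev}_i^*\alpha_i\Big).\tag{1}$$
*Here $\rho$ is a tautological relation on $\overline{\mathcal M}_{g,n+N}$, $\mathrm{st}$ is stabilization, $\alpha_i\in CH^*(X)$, and $\pi$ forgets the last $N$ markings. In particular, every universal relation is obtained from curves.*

Theorem 4.3 gives an explicit classification. For Bae's second question, Theorem A shows that integrating universal relations gives only identities that are obtained by integrating pull-backs of relations on stable curves.

**Corollary 1.1.**

1. *All of Bae's twisted DR relations are combinations of the elements (1).*
2. *Pull-backs of tautological relations on $\mathfrak M_{g,n}$ are combinations of the elements (1).*
3. *For $g\le1$, all universal relations are generated, under pull-back, push-forward and multiplication, by four relations: WDVV, Getzler's relation, and the boundary expressions for $\psi_1$ on $\overline{\mathcal M}_{0,3}$ and $\overline{\mathcal M}_{1,1}$.*

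Part 3 answers the finiteness question of [Ba, §4.3] for universal relations.

Let $F_m:\overline{\mathcal M}_{g,n+m}\to\mathfrak M_{g,n}$ forget $m$ markings without stabilizing.

**Theorem B.** *For each $d$ there is an $m_0$ such that*
$$F_m^*:CH^d(\mathfrak M_{g,n})\to CH^d(\overline{\mathcal M}_{g,n+m})$$
*is injective for all $m\ge m_0$ and all $(g,n)\ne(1,0)$.*

Bae and Schmitt conjectured this, with $m_0$ allowed to depend on $(g,n)$, and checked cases in genus zero [BS2]. We also express $CH^*(\mathfrak M_{g,n})$ additively in terms of stable curves (Proposition 5.1).

**Theorem C.** *For every projective homogeneous space $X=G/P$, all of $H^*(\overline{\mathcal M}_{0,n}(X,\beta))$ is tautological.*

Oprea conjectured this and proved it in type A [O1] and in codimension one [O2].

**Scope.** Theorem A does not treat coefficients that are non-polynomial functions of the degrees, or identities that hold only after integration. Some universality hypothesis is necessary: Proposition 6.1 gives a relation for lines in a Grassmannian that is not in $I$.

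The proof uses no description of the relations on $\overline{\mathcal M}_{g,N}$. This matters because Pixton's list is now known to be incomplete in cohomology [CK+]. Theorem A and its proof are unchanged if all relations are read in homology.

## 2. The formal calculus

A prestable graph of type $(g,n)$ is the dual graph of a connected nodal $n$-pointed curve of genus $g$. Its *flags* are its legs and half-edges. A vertex $v$ with $n(v)$ flags is *unstable* if $2g(v)-2+n(v)\le0$. The gluing map
$$j_\Gamma:\mathfrak M_\Gamma=\prod_v\mathfrak M_{g(v),n(v)}\to\mathfrak M_{g,n}$$
is representable, finite and unramified. Its normal bundle has Euler class $\prod_{\{h,h'\}}(-\psi_h-\psi_{h'})$, the product being over the edges.

Let $A$ be a commutative graded algebra with $A^0=\mathbb Q$. A decoration of a graph consists of

- a power of $\psi_h$ at each flag $h$;
- an element of $A$ at each leg and each edge;
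- a product of symbols $\kappa_k(\alpha)$ at each vertex, with $k\ge-1$ and $\alpha\in A$.

Decorations are multilinear in $A$. We set $\kappa_{-1}(1)=0$ and $\kappa_0(1)=2g(v)-2+n(v)$, and write $\alpha(x)$ for $\alpha$ placed at the leg $x$. Edges and $\psi$ classes have degree one, and $\kappa_k(\alpha)$ has degree $k+\deg\alpha$. Let $S_{g,n}(A)$ be the span of the decorated graphs, and put $S_{g,n}=S_{g,n}(\mathbb Q)$. Universal expressions are the elements of $S_{g,n}(\mathsf A)[\mathsf d]$.

To define $S_{g,n,\beta}(X)$, take $A=CH^*(X)$ and label the vertices by effective classes $\beta_v$ with sum $\beta$, nonzero at unstable vertices. For a divisor $H$ we set $\kappa_{-1}(H)=\int_{\beta_v}H$. The map $q$ reads $\kappa_k(\alpha)$ as $\pi_*(\psi_x^{k+1}\mathrm{ev}_x^*\alpha)$, caps with the virtual class of the stratum, and pushes forward. Bae's multi-index $\kappa$ classes are equivalent to ours by rule (F1) below. We write $R_{X,\beta}$ for a specialization of $R$, summed over all labelings.

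We use the standard formulas for products and push-forwards [GP, Ba, BS1], and record the ones we need.

**Forgetting a leg $x$ at a vertex $v$.**

(F1) Suppose $\beta_v\ne0$ or $v$ remains stable. Replace each factor $\kappa_j(\alpha')$ at $v$ with $j\ge0$ by $\kappa_j(\alpha')+\psi_x^j\alpha'(x)$, and expand. In each term, delete $x$ and replace its decoration $\psi_x^k\alpha$ by $\kappa_{k-1}(\alpha)$. If $k=0$, there is one further term for each flag $h$ at $v$ with a positive power of $\psi_h$. In that term, the power is lowered by one and $\alpha$ is moved to the leg or edge containing $h$.

(F2) Otherwise $v$ is rational and trivalent, with $\beta_v=0$. At $v$, substitute $\psi=0$, $\kappa_0(\alpha)=\alpha$, and $\kappa_k(\alpha)=0$ for $k\ne0$. Delete $x$ and contract $v$. Place the product of all elements of $A$ at or adjacent to $v$ on the resulting leg or edge.

On unlabeled graphs, define $\pi_*$ by applying (F1), and adding the term (F2) when $v$ is rational, trivalent and not the only vertex. Then $\pi_*$ commutes with specialization. It also commutes with multiplication by $\alpha(i)$ at a remaining leg.

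**Stabilization.** The pull-back $\mathrm{st}^*$ of a decorated stable graph is computed vertex by vertex, multiplicatively, from
$$\mathrm{st}^*\psi_h=\psi_h-[\Delta_h],\qquad \mathrm{st}^*\kappa_k=\pi_*\big((\psi_x-[\Delta_x])^{k+1}\big).\tag{2}$$
Here $\kappa_k=\kappa_k(1)$, and $\Delta_h$ is the one-edge graph that splits off a rational vertex carrying only the leg $h$ [Ba, §2.2].

**Lemma 2.1.** *Let $\rho$ be a combination of decorated stable graphs of degree $d$, with coefficients of absolute value at most $1$. Every graph in $\mathrm{st}^*\rho-\rho$ has an unstable vertex. Its coefficient is bounded in terms of $d$ alone.*

*Proof.* Apart from $\psi_h$ and $\kappa_k$, every term in (2) has a rational vertex with at most two flags. Every degeneration of such a graph also has one. This gives the first claim.

Fix an output graph. Any input graph producing it is a contraction of it. A leg can carry $\psi$ in the input only if it does so in the output, or is the only leg on one side of a separating edge of the output. So the number of relevant inputs is bounded in terms of $d$.

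The number of terms in (2) and their coefficients are bounded independently of $g$ and $n$. The structure constants of the product rule count identifications of at most $d$ edges and distributions of at most $d$ decorations. They are therefore bounded too. ∎

Let $J\subset S_{g,n,\beta}(X)$ be the span of the elements (1). Then $J\subset I\subset\ker q$. The system $J$ is closed under relabeling legs, forgetting legs, and multiplying by classes $\alpha(i)$.

## 3. From prestable curves to stable curves

For a prestable graph $\sigma$, put $S_\sigma=\bigotimes_v S_{g(v),n(v)}$. Call $\gamma\in S_\sigma$ *null* if, for all $m_v\ge 0$, it pulls back to zero in the Chow ring under
$$\prod_v F_{m_v}:\prod_v\overline{\mathcal M}_{g(v),n(v)+m_v}\to\mathfrak M_\sigma .$$

**Proposition 3.1.** *If $\gamma\in S_{g,n}$ is null, then $\gamma_{X,\beta}\in J$ for all $X$ and $\beta$.*

The idea is to add many markings, each weighted by an ample class. The terms in which the curve is still unstable become exponentially small.

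*Proof.* Assume $\gamma$ is homogeneous of degree $d$. If $\beta=0$, graphs with an unstable vertex specialize to zero. Then $\gamma_{X,0}=(\mathrm{st}^*\rho)_{X,0}$, where the relation $\rho$ is the stable part of $\gamma$.

Now let $\beta\ne0$. Choose an ample divisor $H$ with $D=\int_\beta H\ge2$, and write $D_v=\int_{\beta_v}H$.

The pull-back of $\gamma$ to $\mathfrak M_{g,n+m}$ is represented by the following element $\gamma_m$. Attach legs $x_1,\dots,x_m$ in all ways, and replace $\kappa_k$ at $v$ by $\kappa_k-\sum_{x_i\in v}\psi_{x_i}^k$. The coefficients of $\gamma_m$ are bounded independently of $m$. Since $\gamma$ is null, the stable part $\rho_m$ of $\gamma_m$ is a relation on $\overline{\mathcal M}_{g,n+m}$. By Lemma 2.1, for large $m$,
$$\varepsilon_m=\gamma_m-\mathrm{st}^*\rho_m$$
is a combination of graphs with an unstable vertex, with coefficients bounded independently of $m$. Define
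$$\Pi_m(y)=\pi_*\big(y_{X,\beta}\cdot H(x_1)\cdots H(x_m)\big).$$
Then
$$\Pi_m(\gamma_m)\equiv\Pi_m(\varepsilon_m)\pmod J.\tag{3}$$
Both sides lie in a finite-dimensional space $V$ independent of $m$, spanned by the labeled graphs of degree $d$ decorated using powers of $H$.

Expand $\Pi_m$ completely by (F1) and (F2), treating $H$ as a symbol. In a given term, call $x_i$ *inert* if forgetting it produces the scalar $\kappa_{-1}(H)=D_v$. We make two observations about nonzero terms.

First, at most $2d$ points are not inert. The factors $H$ of such points survive in the final decoration. They occur in powers $H^k$ at legs or edges, or in symbols $\kappa_j(H^k)$ with $(j,k)\ne(-1,1)$. Each of these has degree at least $k/2$.

Second, inert points do not interact with the other steps. Any step that alters the leg $x_i$ multiplies its decoration by a further power of $H$. So an inert point starts with no $\psi$ class and is never altered. It lies on a vertex with $\beta_v\ne0$, so it has no effect on contractions or on the allowed labelings.

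For $\Pi_m(\gamma_m)$, choose the set of $j$ non-inert points and their part of the expansion. Each remaining point then contributes $\sum_vD_v=D$ independently. Hence
$$D^{-m}\Pi_m(\gamma_m)=\sum_{j=0}^{2d}\binom mjD^{-j}c_j=:P(m),$$
where the $c_j\in V$ do not depend on $m$ and $c_0=\gamma_{X,\beta}$.

For $\Pi_m(\varepsilon_m)$, there are $O(m^{2d})$ choices for everything except the positions of the inert points. Some vertex $u$ is unstable. It has $D_u\ge1$ and carries at most two of the points. Summing over the positions of the inert points therefore gives $O(m^2(D-1)^m)$. Thus $D^{-m}\Pi_m(\varepsilon_m)\to0$ in $V\otimes\mathbb R$.

By (3), the polynomial $P(m)$ tends to zero in $(V/(V\cap J))\otimes\mathbb R$. It therefore vanishes identically there. Setting $m=0$ gives $\gamma_{X,\beta}\in J$. ∎

For $\gamma\in S_\sigma$, and classes $\alpha=(\alpha_\epsilon)$ indexed by the legs and edges $\epsilon$ of $\sigma$, let $[\sigma,\gamma,\alpha]$ be the decorated graph sum obtained by gluing.

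**Proposition 3.2.** *If $\gamma\in S_\sigma$ is null and $\alpha_\epsilon\in CH^*(X)$, then $[\sigma,\gamma,\alpha]_{X,\beta}\in J$.*

*Proof.* Choose integers $k_e\ge0$. Subdivide each edge $e$ of $\sigma$ by a rational vertex $u_e$ with $k_e+1$ new legs. Insert $\gamma$ at the old vertices and $1$ at the new ones. The resulting graph sum is null, because its pull-back by $F_m$ is a sum of gluing push-forwards of pull-backs of $\gamma\otimes1$. By Proposition 3.1, its specialization lies in $J$.

Take $H$ ample. At each $u_e$, multiply by $H$ at $k_e$ of the new legs and forget these legs. By (F1), we obtain the specialization of the graph sum with all $k_e=0$, with each labeling weighted by $\prod_eD_{u_e}^{k_e}$.

By linearity we may instead use the weight $\prod_ep(D_{u_e})$ for any polynomial $p$. Choose $p$ with $p(0)=1$ that vanishes at $1,\dots,\int_\beta H$. Only labelings with all $\beta_{u_e}=0$ remain.

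Now multiply the last new leg at $u_e$ by $\alpha_e$ and forget it. By (F2), this contracts $u_e$ and places $\alpha_e$ on $e$. Finally, multiply by the classes at the legs of $\sigma$. ∎

## 4. Classification of universal relations

### 4.1. Test families

A *test family* is a family $\mathcal C\to B$ of prestable curves of type $(g,n)$, with $B$ smooth, connected and projective, and $\mathcal C$ a projective scheme. Put $A_{\mathcal C}=\operatorname{Sym}(\operatorname{Pic}(\mathcal C)_{\mathbb Q})$. An element of $S_{g,n}(A_{\mathcal C})$ has a *value* in $CH^*(B)$: for each graph $\Gamma$, cap its decoration with $j_\Gamma^![B]$ and push forward to $B$.

**Lemma 4.1.** *A universal relation has value zero on every test family, under every graded homomorphism $\mathsf A\to A_{\mathcal C}$ and for every rational value of $\mathsf d$.*

*Proof.* As in [BHPSS], we use maps to large projective spaces. Choose a finite-dimensional subspace $V\subset\operatorname{Pic}(\mathcal C)_{\mathbb Q}$ containing an ample class, and $K\ge1$, such that all variables occurring in the relation map to $\operatorname{Sym}^{\le K}V$.

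Call a line bundle *good* if it is very ample and has vanishing $H^1$ on every fibre. Any line bundle becomes good after all sufficiently large ample twists, so good classes are Zariski dense in $V$. We can therefore choose good classes $\ell_1,\dots,\ell_s\in V$ whose truncated exponentials span $\operatorname{Sym}^{\le K}V$.

For all large $N_i$, these classes define a map $f:\mathcal C\to X=\prod_i\mathbb P^{N_i}$. By the Euler sequence, $H^1(C_b,f^*T_X)=0$ on every fibre. So $B$ maps to the unobstructed open substack $U\subset\overline{\mathcal M}_{g,n}(X,\beta)$. This substack is smooth over $\mathfrak M_{g,n}$, and on it virtual classes are ordinary fundamental classes.

The images of the $a_i$ are pull-backs of polynomials in the hyperplane classes. Pulling the relation back to $B$ shows that its value is zero when
$$\mathsf d+\mathrm{ch}_1+\mathrm{ch}_2+\cdots=\sum_i(N_i+1)e^{\ell_i}-s .$$
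The value is polynomial in the $N_i$, so it vanishes for all $N_i\in\mathbb Q$. The right side, truncated in degree $K$, then takes every value in $\operatorname{Sym}^{\le K}V$. ∎

The same construction interprets $\pi_*$ on a test family. Put
$$\mathcal C^{[\ell]}=B\times_{\overline{\mathcal M}_{g,n}(X,\beta)}\overline{\mathcal M}_{g,n+\ell}(X,\beta).$$
It is flat and proper over $B$. It parametrizes $(n+\ell)$-pointed curves $C'$ with a contraction $C'\to C_b$, whose contracted components are rational with at least three special points. By base change, the value of $\pi_*Y$ is the push-forward of the value of $Y$ on $[\mathcal C^{[\ell]}]$.

### 4.2. A normal form

Consider expressions in $S_{g,n}(\mathbb Q[a_1,\dots,a_r])$ that are multilinear in $a_1,\dots,a_r$. The degrees of the variables play no role here.

A *pattern* is a prestable graph $\sigma$ of type $(g,n+\ell)$, together with a map $j\mapsto\epsilon(j)$ from $\{1,\dots,r\}$ to its set of legs and edges. We require the image to contain all edges and all $\ell$ *new* legs. There are finitely many patterns up to isomorphism and reordering of the new legs, and we fix one representative of each. An automorphism of a pattern fixes every leg and edge, but may reverse edges.

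Put $a_\epsilon=\prod_{\epsilon(j)=\epsilon}a_j$. For $\gamma\in S_\sigma$ define
$$\Phi_\sigma(\gamma)=\pi_*[\sigma,\gamma,(a_\epsilon)],$$
where $\pi$ forgets the new legs.

**Lemma 4.2.** *Every multilinear expression can be written as $\sum_\sigma\Phi_\sigma(\gamma_\sigma)$ with $\gamma_\sigma\in S_\sigma^{\operatorname{Aut}\sigma}$.*

*Proof.* Let $M$ be a graph decorated by monomials. Replace each factor $\kappa_k(b)$ with $b\ne1$ by a new leg decorated with $\psi^{k+1}b$, and call the result $M'$. Contracting the edges that carry no variable gives a pattern $\sigma$, and $\pi_*M'=\Phi_\sigma(\gamma)$ for some $\gamma$.

By (F1) and (F2), $\pi_*M'$ equals $M$ plus terms with fewer $\kappa$ factors. Induction on the number of these factors gives the decomposition. Averaging $\gamma$ over $\operatorname{Aut}\sigma$ does not change $\Phi_\sigma(\gamma)$. ∎

**Theorem 4.3.** *Let $R=\sum_\sigma\Phi_\sigma(\gamma_\sigma)$ with $\gamma_\sigma\in S_\sigma^{\operatorname{Aut}\sigma}$. The following are equivalent.*

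(a) *$R$ has value zero on every test family whenever the $a_j$ are first Chern classes of line bundles.*

(b) *Every $\gamma_\sigma$ is null.*

(c) *Every specialization of $R$, to classes of any degrees, lies in $J$.*

*Proof.* Proposition 3.2 gives (b)⇒(c), and Lemma 4.1 gives (c)⇒(a).

Assume (a). By the implications just proved, we may discard all terms with $\gamma_\sigma$ null. Suppose some terms remain. Among them, choose $\sigma$ with the largest number $\ell$ of new legs. We will show that $\gamma_\sigma$ is null, a contradiction.

Fix numbers $m_v$ and a surjection
$$B_0\to\prod_v\overline{\mathcal M}_{g(v),n(v)+m_v}$$
from a smooth connected projective variety. Pull-back to $B_0$ is injective, so it suffices to prove $\gamma_\sigma|_{B_0}=0$. Call the $m_v$ extra markings *auxiliary*.

*Step 1: making the $\psi$ classes independent.* Let $B\to B_0$ be a morphism, and let $T_h$ be a line bundle on $B$ for each flag $h$ of $\sigma$. At the marking $h$, attach the projective completion of the total space of $T_h$ along its section at infinity. Take its zero section $z_h$ as the new marking. The tangent line at $z_h$ is $T_h$.

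This construction defines a morphism $B_0\times\prod_hB\mathbb G_m\to\mathfrak M_\sigma$. So the value of $\gamma_\sigma$ on the new curves is a fixed polynomial
$$Q\in CH^*(B_0)[t_h],\qquad\text{evaluated at } t_h=c_1(T_h).$$
Multiply the original curves by $\mathbb A^1$ and blow up the markings $h$ over $0$. This deforms the original curves to the new ones, with $T_h$ the original tangent line. Therefore
$$Q(t_h=-\psi_h)=\gamma_\sigma|_{B_0}.$$
It suffices to prove $Q=0$.

*Step 2: line bundles concentrated at one point.* Choose a positive integer $p_h$ for each half-edge of $\sigma$, and a large $N$. Let
$$B=B_0\times\prod_\epsilon\mathbb P^N,$$
with one factor for each leg and edge of $\sigma$. Let $M_\epsilon$ be the hyperplane bundle of that factor, and $s_\epsilon=c_1(M_\epsilon)$. Apply Step 1 with
$$T_i=M_i\ \text{ for a leg } i,\qquad T_h=M_e^{p_{h'}},\quad T_{h'}=M_e^{p_h}\ \text{ for an edge } e=\{h,h'\}.$$
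Glue along $\sigma$ to obtain $\mathcal C\to B$, with smooth sections $z_i$ and nodal sections $z_e$.

For a leg put $L_i=\mathcal O(z_i)$. For an edge, consider $\mathcal O(p_hz_h+p_{h'}z_{h'})$ on the curves before gluing. Its restrictions to $z_h$ and $z_{h'}$ are both $M_e^{p_hp_{h'}}$, and it is trivialized at all other flags. It therefore descends to a line bundle $L_e$ on $\mathcal C$. Its canonical section vanishes at both points, so that section descends too.

Thus each $L_\epsilon$ has a section whose zero set is exactly $z_\epsilon$, and
$$c_1(L_i)|_{z_i}=s_i,\qquad c_1(L_e)|_{z_e}=p_hp_{h'}s_e .$$
The bundle $\omega_{\mathcal C/B}(\text{auxiliary markings})\otimes\bigotimes_\epsilon L_\epsilon^2$ has positive degree on every component of every fibre, so $\mathcal C$ is projective. Keep only the first $n$ markings. We evaluate $R$ on this test family with $a_j=c_1(L_{\epsilon(j)})$.

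*Step 3: only $\sigma$ contributes.* Let $\sigma'$ be a remaining pattern, with $\ell'\le\ell$ new legs. The value of $\Phi_{\sigma'}(\gamma_{\sigma'})$ is pushed forward from
$$W=\mathcal C^{[\ell']}\times_{\mathfrak M_{g,n+\ell'}}\mathfrak M_{\sigma'}.$$
The marking or node carrying $a_j$ defines a map $e_j:W\to\mathcal C$. The class being pushed forward has the factor $\prod_jc_1(e_j^*L_{\epsilon(j)})$. This factor vanishes unless the chosen sections have a common zero, that is, unless some $w\in W$ has $e_j(w)\in z_{\epsilon(j)}$ for all $j$.

Consider the contraction $C'\to C_b$ at such a point. The $\ell$ new legs of $\sigma$ give distinct smooth unmarked points of $C_b$. Each is the image of a marking or a node of $C'$. Each is therefore the image of a new marking, since a contracted tree over such a point must contain one.

As $\ell'\le\ell$, the new markings of $C'$ map bijectively to these points, and $C'=C_b$. Every edge of either pattern carries a variable. Hence the legs and edges of $\sigma'$ are exactly the points $z_\epsilon$, and they carry the same variables. So $\sigma'=\sigma$.

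*Step 4: the contribution of $\sigma$.* Choose one variable at each new leg. The corresponding sections cut out a copy of $B$ in $\mathcal C^{[\ell]}$ transversally, because $\mathcal C^{[\ell]}$ agrees with the fibre power of $\mathcal C$ near distinct smooth unmarked points. We are left with a class on $B\times_{\mathfrak M_{g,n+\ell}}\mathfrak M_\sigma$.

This space is finite and unramified over $B$. The common zeros in Step 3 form $|\operatorname{Aut}\sigma|$ disjoint sections, which are open and closed. On each of them the excess class is
$$\prod_e(-\psi_h-\psi_{h'})=\prod_e(p_h+p_{h'})s_e .$$
Let $r_\epsilon$ be the number of variables at $\epsilon$. Since $\gamma_\sigma$ is invariant, the value of $R$ is
$$|\operatorname{Aut}\sigma|\;Q(t)\prod_{i\le n}s_i^{r_i}\prod_{i>n}s_i^{r_i-1}\prod_e(p_h+p_{h'})s_e\,(p_hp_{h'}s_e)^{r_e},$$
where $t_i=s_i$, $t_h=p_{h'}s_e$ and $t_{h'}=p_hs_e$.

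By (a) this is zero for all $N$. Hence $Q(t)=0$ in $CH^*(B_0)[s_\epsilon]$ under this substitution, for all positive integers $p_h$. The linear subspaces defined by these substitutions have Zariski dense union in the space of all $t$. Therefore $Q=0$. ∎

### 4.3. Proofs of Theorem A and Corollary 1.1

*Proof of Theorem A.* Let $R$ be a universal relation. By Lemma 4.1, it vanishes on test families with $\mathsf d$ and all generators of $\mathsf A$ treated as independent variables. The same then holds for each coefficient of a power of $\mathsf d$, for each multihomogeneous component of such a coefficient, and for the full polarization of such a component.

Let $R'$ be one of these polarizations. It is multilinear in variables $a_j$ of degrees $k_j\ge1$. Given a test family and line bundles $L_j$, multiply its base by $\mathbb P^N$, with hyperplane class $h$. Substitute $a_j=h^{k_j-1}c_1(L_j)$. The resulting value is $h^{\sum(k_j-1)}$ times the value at $a_j=c_1(L_j)$. Taking $N$ large shows that $R'$ satisfies Theorem 4.3(a).

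By Lemma 4.2 and Theorem 4.3, all specializations of $R'$ lie in $J$. Every specialization of $R$ is a linear combination of specializations of such polarizations. ∎

*Proof of Corollary 1.1.* The DR relations of [Ba, §3] involve a divisor $\xi$ and integers $k,b_1,\dots,b_n$, with $n\ge1$ and $\sum b_i=\int_\beta\xi+k(2g-2+n)$. The coefficient of each decorated graph is polynomial in these integers and in the vertex degrees of $\xi$, by the theorem of Pixton and Zagier [Pi, Sp]. Eliminate $b_1$ using the constraint, and write the vertex degrees as $\kappa_{-1}(\xi)$.

This gives a universal expression. It is a relation for integral $\xi$ by Bae's theorem, and for rational $\xi$ by polynomiality under scaling. Theorem A gives part 1.

Part 2 is Proposition 3.1. Part 3 follows from Theorem A and the description of all relations on $\overline{\mathcal M}_{0,N}$ [Ke] and $\overline{\mathcal M}_{1,N}$ [Pe]. ∎

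## 5. The Chow ring of the stack of prestable curves

Assume $(g,n)\ne(1,0)$. We use Kresch's Chow groups, as extended in [BS1].

Call a prestable graph $\tau$ *reduced* if every edge meets an unstable vertex. Let $\overline{\mathcal M}_\tau$ be the product of the spaces $\overline{\mathcal M}_{g(v),n(v)}$ over its stable vertices, and put
$$\mathfrak M_\tau^\circ=\overline{\mathcal M}_\tau\times\prod_{u\text{ unstable}}\mathfrak M^{\rm sm}_{0,n(u)} .$$
For $n(u)=1,2$, the smooth loci are $B(\mathbb G_a\rtimes\mathbb G_m)$ and $B\mathbb G_m$. Therefore
$$CH^*(\mathfrak M_\tau^\circ)=CH^*(\overline{\mathcal M}_\tau)[t_u],$$
and the $\psi$ classes at $u$ are $\pm t_u$. The only exception is the one-vertex graph of type $(0,0)$. There the ring is $CH^*(BPGL_2)=\mathbb Q[t^2]\subset CH^*(B\mathbb G_m)$.

**Proposition 5.1.** *There is an isomorphism of vector spaces*
$$CH^d(\mathfrak M_{g,n})\cong\bigoplus_{\tau\ \mathrm{reduced}}CH^{d-|E(\tau)|}(\mathfrak M_\tau^\circ)^{\operatorname{Aut}\tau}.$$
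*A class of degree $d$ is zero if it vanishes on $\mathfrak M_\tau^\circ$ for every reduced $\tau$ with at most $d$ edges.*

*Proof.* We use the Euler class criterion of Atiyah and Bott [AB], which Fulghesu [Fu] applied to rational curves with few nodes. Here we stratify by
$$w(C)=\dim\operatorname{Aut}(C)=\sum_{u\text{ unstable}}(3-n(u)).$$
The substacks $U_k=\{w\le k\}$ are open and of finite type, and they exhaust $\mathfrak M_{g,n}$.

Each curve determines a reduced graph, by contracting the edges with both ends stable. Degenerating an unstable component strictly increases $w$. Indeed, a tree with $V$ vertices and $a$ legs has $\sum_v(3-n(v))=V+2-a$. So the preimage of $U_{w(\tau)}$ in $\mathfrak M_\tau$ is exactly $\mathfrak M_\tau^\circ$. Hence $U_k\setminus U_{k-1}$ is the disjoint union of the smooth closed substacks $[\mathfrak M_\tau^\circ/\operatorname{Aut}\tau]\subset U_k$ with $w(\tau)=k$.

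The normal bundle of such a substack has Euler class $\prod_e(-\psi_h-\psi_{h'})$. Each factor has a nonzero linear term in the $t_u$. This is because every edge meets an unstable vertex, and a loop at an unstable vertex occurs only in type $(1,0)$. The Euler class is therefore not a zero divisor.

By the self-intersection formula, push-forward from the stratum followed by restriction is injective. The excision sequences for $U_{k-1}\subset U_k$ are thus short exact. Both claims follow by induction on $k$, since strata of codimension greater than $d$ do not contribute. ∎

*Proof of Theorem B.*

*Step 1: the kernels decrease.* Suppose $2g-2+n+m>0$. The maps $F_{m+1}$ and $F_m\circ\pi$ agree away from the sections and nodes of the universal curve $\overline{\mathcal M}_{g,n+m+1}$. The class $\psi_{n+m+1}$ vanishes on those loci. By excision,
$$\pi_*(\psi_{n+m+1}F_{m+1}^*\gamma)=(2g-2+n+m)F_m^*\gamma .$$
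So $\ker F_{m+1}^*\subset\ker F_m^*$ (compare [BS2, §3.1]).

*Step 2: genus zero.* All classes on $\mathfrak M_{0,a}$ are tautological [BS2]. A class killed by every $F_m^*$ is thus represented by a null expression. By Proposition 3.1 and Lemma 4.1, it vanishes on every test family.

For a reduced tree $\tau$, take the family over $\overline{\mathcal M}_\tau\times\prod_u\mathbb P^N$ whose unstable components are $\mathbb P(\mathcal O\oplus\mathcal O(1))$, with special points among the zero and infinity sections. It is projective: since $\tau$ is a tree, relatively ample bundles on the pieces can be twisted from the base so that they agree at the nodes. For large $N$, this family detects any given class on $\mathfrak M_\tau^\circ$. By Proposition 5.1, our class is zero.

The groups $CH^i(\mathfrak M_{0,a})$ are finite-dimensional. By Step 1, there is therefore a $k\ge3$ such that $F_k^*$ is injective on $CH^{\le d}(\mathfrak M_{0,a})$ for $a=0,1,2$.

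*Step 3: any genus.* Put $m_0=(d+1)k$. Suppose $\gamma\in CH^d(\mathfrak M_{g,n})$ satisfies $F_m^*\gamma=0$ for some $m\ge m_0$. Let $\tau$ be reduced with at most $d$ edges, so that it has $b\le d+1$ unstable vertices. Consider
$$\overline{\mathcal M}_\tau\times\prod_u\overline{\mathcal M}_{0,n(u)+k}\xrightarrow{\ \phi\ }\overline{\mathcal M}_\tau\times\prod_u\mathfrak M_{0,n(u)}\longrightarrow\mathfrak M_{g,n}.$$
The composite factors through $F_{bk}$, so it kills $\gamma$ by Step 1.

The exterior product map from the tensor product of the Chow rings of the displayed factors is an isomorphism for the first space [Ke] and a surjection for the second [BS2]. By Step 2, $\phi^*$ is therefore injective in degree $d$. So $\gamma$ vanishes on the second space, and hence on its open substack $\mathfrak M_\tau^\circ$. Proposition 5.1 gives $\gamma=0$. ∎

## 6. Homogeneous targets in genus zero

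For a smooth quotient stack $Y$, write $PH(Y)=\bigoplus_kW_kH^k(Y)$ for the pure part of its cohomology [De]. We use two standard facts.

(i) Restriction to an open substack is surjective on $PH$.

(ii) If $Y\to Y'$ is a torsor under a connected linear group $K$, then $PH(Y)=PH(Y')/(H^{>0}(BK))$.

For $K=\mathbb G_m$, fact (ii) follows from the Gysin sequence and weights. The general case follows by factoring through $Y/T$ for a maximal torus $T$, since $H^*(Y/T)=H^*(Y')\otimes_{H^*(BK)}H^*(BT)$.

*Proof of Theorem C.* For $\beta=0$ the space is $\overline{\mathcal M}_{0,n}\times X$, and the result is Keel's theorem. Otherwise we induct on the degree of $\beta$, and then on $n$.

The reduction to smooth domains is Oprea's [O1]. The moduli stack is smooth and proper, with normal crossings boundary. Let $\mathcal M$ be the open locus of smooth domains. By [De, III, 8.2.8], the kernel of restriction to $\mathcal M$ is spanned by push-forwards from the spaces
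$$\overline{\mathcal M}_{0,n_1+1}(X,\beta_1)\times_X\overline{\mathcal M}_{0,n_2+1}(X,\beta_2).$$
By homogeneity, the evaluation maps are locally trivial fibrations with projective orbifold fibres. Their Leray spectral sequences degenerate, and $X$ is simply connected. By Leray–Hirsch, the cohomology of the fibre product is generated by that of its factors. It is tautological by induction. It remains to show that tautological classes span $PH(\mathcal M)$.

Let $U=\operatorname{Mor}_\beta(\mathbb P^1,X)$, and let $L$ be the Levi quotient of $P$. A map $\mathbb P^1\to G/P$ is a reduction to $P$ of the trivial $G$-bundle. Triviality of a $G$-bundle on $\mathbb P^1$ is an open condition, because $H^1(\mathbb P^1,\mathfrak g\otimes\mathcal O)=0$. So $[U/G]$ is open in the smooth stack $\operatorname{Bun}_P(\mathbb P^1)$. It lies over the single component of $\operatorname{Bun}_L(\mathbb P^1)$ determined by $\beta\in\pi_2(X)$.

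Filtering the unipotent radical of $P$ by vector groups writes $\operatorname{Bun}_P\to\operatorname{Bun}_L$ as a composite of torsors under vector bundle stacks. This map therefore induces an isomorphism in cohomology. By the Atiyah–Bott theorem [AB, HS], the cohomology of each component of $\operatorname{Bun}_L$ is generated by the Künneth components of the characteristic classes of the universal bundle. In any fixed degree we may replace these components by open quotient substacks of finite type.

Facts (i) and (ii) now show that $PH(U)$ is generated by the Künneth components of the classes $f^*\alpha$. Here $\alpha\in H^*(X)$, and $f:\mathbb P^1\times U\to X$ is the universal map. The two components are $\pi_*f^*\alpha$ and $-\tfrac12\pi_*(c_1(\omega_\pi)f^*\alpha)$. They are induced by the tautological classes
$$\kappa_{-1}(\alpha)\qquad\text{and}\qquad-\tfrac12\Big(\kappa_0(\alpha)-\sum_i\mathrm{ev}_i^*\alpha\Big).$$

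If $n\ge3$, then $\mathcal M=U\times\mathcal M_{0,n}$ and $PH(\mathcal M_{0,n})=\mathbb Q$, so we are done.

If $n\le2$, then $\mathcal M=[U/K]$, where $K$ is the connected automorphism group of the $n$-pointed line. By (ii) and induction on degree, $PH(\mathcal M)$ is generated by the classes above and $H^*(BK)$. The latter is generated by $\kappa_2$ for $n=0$ and by $\psi_1$ for $n=1,2$. ∎

Oprea also proposed that all genus zero relations come from curves (see [O2] and [Ba, §4.3]). If this is read as membership in $I$, it fails even for Grassmannians.

**Proposition 6.1.** *Let $X=\operatorname{Gr}(2,N)$ with $N\ge5$, let $c_i=c_i(\mathcal S^\vee)$ for the tautological subbundle $\mathcal S$, and let $\beta$ be the class of a line. Then*
$$R=c_2(1)-c_1(1)\,\kappa_{-1}(c_2)+\kappa_{-1}(c_2)^2\in S_{0,1,\beta}(X)$$
*is a relation that does not lie in $I$.*

*Proof.* A line consists of the planes $\mathcal S$ with $\mathcal S_1\subset\mathcal S\subset\mathcal S_3$ for a fixed flag. Put $x=c_1(\mathcal S_1^\vee)$ and $y=c_1((\mathcal S/\mathcal S_1)^\vee)$. Then $\kappa_{-1}(c_2)=x$, so $q(R)=xy-(x+y)x+x^2=0$.

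Define strata algebras with decorations in the polynomial ring $\mathbb Q[c_1,c_2]$ and with nonnegative integer labels, setting $\kappa_{-1}(c_1)$ equal to the label. They surject onto the strata algebras of $X$, compatibly with all operations. The map $\mathbb Q[c_1,c_2]\to CH^*(X)$ is an isomorphism in degrees at most three, so these surjections are isomorphisms in degrees at most two. If $R$ were in $I$, it would therefore lie in the corresponding ideal for the polynomial ring.

Consider the smooth stacks of rational prestable curves with a rank two bundle whose degree is nonnegative on every component and positive on unstable components. The product, gluing and forgetting formulas hold on these stacks, as do the relations pulled back from curves. So that ideal vanishes on them.

Take $\mathbb P^1\times\mathbb P^2\to\mathbb P^2$ with a constant section and the degree one bundle $\mathcal O(2,1)\oplus\mathcal O(-1,0)$. With $h$ the hyperplane class of $\mathbb P^2$, we have $c_1(1)=h$, $c_2(1)=0$ and $\kappa_{-1}(c_2)=-h$. The value of $R$ is $2h^2\ne0$. ∎
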